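# Cuspidal supports and Koszul duality for all smooth Higgs branches

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $V$ be any representation of a connected reductive group $G$. We show that every simple equivariant D-module on $V$ with nilpotent singular support has a unique cuspidal support, proving a conjecture of Webster. We deduce that the integral categories $\mathcal O$ of the Higgs and Coulomb branches of $(G,V)$ are Koszul dual, for sufficiently deep flavors, whenever the Higgs branch is a free quotient.

## 1. Introduction

Let $G\supset B\supset T$ be a connected complex reductive group, a Borel subgroup and a maximal torus, with Weyl group $W$. Let $V$ be a representation, $M=T^*V$, and $\mu$ the moment map. A character $\xi$ defines the Higgs branch $X=\mu^{-1}(0)^{ss}/G$. The central prediction of symplectic duality [BLPW] is that its category $\mathcal O$ is Koszul dual to that of the Coulomb branch [BFN].

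**Previous results.** Webster [W] described the Coulomb category for every $(G,V)$. His comparison with the Higgs category rests on two hypotheses about simple D-modules: $(\dagger')$ for full faithfulness and $(\dagger)$ for an equivalence. The latter is known for quivers of finite or affine A type [W2] and for smooth hypertoric varieties, where the duality is due to [BLPW2].

Webster expected the duality to hold in all smooth cases. He also conjectured a theory of cuspidal supports for arbitrary $V$ [W, §2.11]. Such a theory was known for tori [W] and graded Lie algebras [LY]. For loop-free quivers it contains Lusztig's conjectured microlocal characterization of his sheaves, which is proved in affine type in [H] and announced in general in [FLX]. For arbitrary quivers, the recent comparisons of the two branches in [OAI, VV] concern the Hikita conjecture.

### Cuspidal supports

Fix $\lambda\in(\mathfrak g^*)^G$. A *module* is a $\lambda$-twisted strongly equivariant D-module. A coherent complex is *nilpotent* if its singular support lies in the nullcone of $G$ in $M$.

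For a cocharacter $\beta$, let $\operatorname{Ind}_\beta$ be parabolic induction from the fixed pair $(G_\beta,V^\beta)$, and let $R_\beta$ be its left adjoint (§2). Call $\beta$ *trivial* if it acts trivially on $V\oplus\mathfrak g$. The trivial cocharacters generate a torus $T_0$. A simple nilpotent module $K$ is *cuspidal* if $R_\beta K=0$ for all nontrivial $\beta$.

**Theorem A.** *Let $(G,V,\lambda)$ be arbitrary.*

1. *Every simple nilpotent module is a summand of a shift of $\operatorname{Ind}_\gamma K$ with $K$ cuspidal. The triple $(G_\gamma,V^\gamma,K)$ is unique up to conjugacy.*
2. *Simple nilpotent modules with non-conjugate triples have no Ext in any degree.*
3. *If a cuspidal module exists, then $\dim V=\dim G/T_0$. Every cuspidal module is the clean extension of a local system on one orbit. If $\lambda=0$ and $V\neq0$, this local system is nontrivial.*

Webster's conjecture follows by taking for $G$ the product of the gauge group and a maximal flavor torus. Indeed, a regular simple module with nilpotent singular support is locally constant along the flavor orbits, hence twisted equivariant.

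### The duality

Take $\lambda=0$, and let $\sigma$ be a linear $\mathbb C^\times$-action on $V$ commuting with $G$. Put
$$\Lambda=\{x\in M:\ \lim_{t\to0}\sigma(t)[x]=0\text{ in }M/\!/G\}.$$
Let $p\mathcal O$ consist of the finitely generated modules with singular support in $\Lambda$ on which the vector field of $\sigma$ acts locally finitely.

Write $\operatorname{Hom}^*_\xi$ for morphisms in the quotient of the equivariant derived category by the complexes with $\xi$-unstable singular support. The image $\mathcal O_H$ of $p\mathcal O$ in this quotient is the Higgs category $\mathcal O$. For a free quotient, it is the geometric category $\mathcal O$ of [BLPW].

In the "mid" normalization of [W], an *integral flavor* amounts to such a $\sigma$ and a coset $\Gamma$ of $X_*(T)$ among the rational cocharacters of $T\times\mathbb C^\times$. The elements of $\Gamma$ have positive last component, integer weights on $\mathfrak g$, and weights in $\frac12+\mathbb Z$ on $V$. Let $\mathcal O_C$ be the corresponding integral Coulomb category $\mathcal O$. In the signs of [W], it has the reflected flavor and character $-\xi$.

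For $\gamma\in\Gamma$, let $L_\gamma$ be the direct image of the constant sheaf under $G\times^{B'}V_{\gamma>0}\to V$, where $B'\supset T$ is any Borel subgroup preserving $V_{\gamma>0}$. Let $\mathcal O_H^{\rm pr}\subset\mathcal O_H$ be the Serre subcategory generated by the simple summands of the $L_\gamma$.

Call $\Gamma$ *deep* if it meets every chamber that the weights of $V$ cut out in $\Gamma+\mathfrak t_{\mathbb R}$. Every large odd multiple of a flavor is deep and has the same $\mathcal O_H$.

**Theorem B.** *Suppose $G$ acts on $\mu^{-1}(0)^{ss}$ with finite stabilizers. Let $S$ be the sum of the simple objects of $\mathcal O_H^{\rm pr}$, and put $E=\operatorname{Hom}^*_\xi(S,S)$.*

1. *$\mathcal O_C$ is equivalent to the category of finite-dimensional $E$-modules, compatibly with gradings.*
2. *The triangulated category generated by $S$ is $\operatorname{Perf}(E)$, where $E$ has zero differential. The category $\mathcal O^{\rm pr}_H$ is that of finite-dimensional nilpotent modules over the quadratic dual $E^!$. Thus $\mathcal O_H^{\rm pr}$ is the Koszul dual of $\mathcal O_C$ in the sense of [W].*
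3. *If $\Gamma$ is deep, then $\mathcal O_H^{\rm pr}$ is a direct summand of $\mathcal O_H$. If moreover $G$ acts freely on $\mu^{-1}(0)^{ss}$, then $\mathcal O_H^{\rm pr}=\mathcal O_H$.*

This covers all Nakajima quiver varieties with generic stability, including wild quivers and quivers with loops. The fixed points of $\sigma$ need not be isolated. When they are, we obtain the Koszulity predicted in [BLPW, §5].

**Corollary C.** *If $G$ acts freely on $\mu^{-1}(0)^{ss}$, $\Gamma$ is deep and $X^\sigma$ is finite, then $\mathcal O_H$ and $\mathcal O_C$ are module categories of dual finite-dimensional Koszul algebras.*

We do not treat the other parts of symplectic duality, such as the bijection of special strata.

**Sources of ideas.** Section 3 is an explicit form of the Morse decomposition of McGerty–Nevins [MN1], which we prove directly. The key step, Proposition 6, was suggested by the relation between duality and long wall-crossing in [BL]. Proposition 9 adapts the Atiyah–Bott argument [AB], and Lemma 11 follows [BLPW, §6].

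## 2. Induction and restriction

For $H\subset G$, let $D_H(V)$ be the bounded derived category of $\lambda$-twisted D-modules on the stack $V/H$, with no finiteness assumption. Forgetting equivariance is normalized to be t-exact, and $\operatorname{Av}$ denotes its right adjoint.

Let $\mathcal D$ be the ring of differential operators on $V$, filtered by order. Good filtrations are always taken group-stable. The set $SS(A)\subset M$ is the union of the characteristic varieties of the finitely generated submodules of the $H^j(A)$. By the composition factors of a complex we mean those of its cohomology.

Let $H$ be $G$ or $B$, and let $\beta$ be a cocharacter of $T$. Subscripts such as $\geq0$ refer to $\beta$-weights. Consider $V^\beta\xleftarrow{q}V_{\geq0}\xrightarrow{p}V$, and the analogous maps $q^-,p^-$ for $-\beta$. Put
$$\operatorname{Ind}_\beta=\operatorname{Av}_{H_{\geq0}}^H\,p_*q^!,\qquad R_\beta=q^-_*(p^-)^!.$$

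Braden's theorem, in the form of [DG], says that $q^-_*(p^-)^!$ is left adjoint to $p_*q^!$ on $\beta$-equivariant complexes, holonomic or not. The counit is invertible by base change. Since $H_{\geq0}/H_\beta$ is contractible, $R_\beta$ is left adjoint to $\operatorname{Ind}_\beta$. (If $\lambda(\beta)\notin\mathbb Z$, then $D_{H_\beta}(V^\beta)=0$ and this is vacuous.)

For $H=G$, the functor $\operatorname{Ind}_\beta$ is a smooth pullback followed by a proper pushforward. So, up to even shifts, it commutes with the duality $\mathbb D$ and has right adjoint $R_{-\beta}$. It is transitive: $\operatorname{Ind}_\beta\operatorname{Ind}^{G_\beta}_\gamma=\operatorname{Ind}_{r\beta+\gamma}$ for $r\gg0$.

Let $\mathfrak a\subset\mathcal D$ be the span of the linear generators of negative weight. Up to shift, $R_\beta A$ is
$$\mathcal K(A)=\mathcal D/\mathfrak a\mathcal D\otimes^L_{\mathcal D}A.$$
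The vector field of $\beta$ lies in $\mathfrak a\mathcal D+\mathbb C$. By strong equivariance, $\beta$ therefore acts on $H^*\mathcal K(A)$ with a single weight $w_0$, independent of $A$.

**Lemma 1.** *For $A\in D_{H_\beta}(V)$ we have $SS(R_\beta A)\subset SS(A)\cap M^\beta$. If $A$ is coherent, so is $R_\beta A$.*

*Proof.* We may assume that $A$ is a finitely generated module. Then $\operatorname{gr}H^*\mathcal K(A)$ is a subquotient of the weight $w_0$ part of $\operatorname{Tor}^{\mathbb C[M]}_*(\mathbb C[M_{\leq0}],\operatorname{gr}A)$. This part is finite over $\mathbb C[M^\beta]$. Its support lies in the projection of $SS(A)\cap M_{\le0}$, which equals $SS(A)\cap M^\beta$ because $SS(A)$ is closed and $\beta$-stable. ∎

Nilpotent complexes are holonomic, since each set $\mu^{-1}(0)\cap G\cdot M_{>0}$ is isotropic. For $H=G$ they are preserved by $\operatorname{Ind}_\beta$. They are preserved by $R_\beta$ because $M^\beta/\!/G_\beta\to M/\!/G$ is finite.

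**Lemma 2.** *Let $\mathcal C_0\subset\mathcal C$ be triangulated subcategories of a triangulated category. The objects $A$ such that every morphism from an object of $\mathcal C$ to $A$ factors through $\mathcal C_0$ form a triangulated subcategory. The dual statement also holds.*

*Proof.* A morphism $C\to A$ factors through $\mathcal C_0$ exactly when it is killed by some $C'\to C$ with cone in $\mathcal C_0$. Let $A_1\to A\to A_2$ be a triangle whose outer terms have the property. Kill the composite to $A_2$, lift to $A_1$, and kill the lift. The octahedral axiom finishes the proof. ∎

## 3. Unstable complexes

Let $\xi$ be a character if $H=G$, and a regular dominant weight if $H=B$. A point $x\in M$ is semistable if some $H$-semi-invariant function of weight $k\xi$, $k>0$, is nonzero at $x$. This is ordinary semistability of $(x,eH)\in M\times G/H$. A complex is *unstable* if its singular support contains no semistable point.

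Restrict the Kirwan–Ness stratification of $M\times G/H$ [Ki; HL, §2.1] to $M\times\{eH\}$. The unstable locus becomes a finite union of strata $S_1,S_2,\dots$, with every $S_{\le i}$ closed. To $S_i$ are attached a cocharacter $\beta=\beta_i$ with $\xi(\beta)>0$ and an open set $Z\subset M^\beta$. With $Y=Z\times M_{>0}$, we have
$$S_i\cong H\times^{H_{\geq0}}Y.$$
For $H=G$ we also use three standard facts:

* $S_i\cap M_{\geq0}=Y$.
* If $gM_{\geq 0}$ meets $Z$, then $g\in G_{\geq0}$.
* $Z$ is the semistable locus for a character $\xi_\beta$ of $G_\beta$ that vanishes on $\beta$.

**Lemma 3.**

1. *$SS(\operatorname{Ind}_\beta K)\subset S_{\le i}$. If $H=G$ and $SS(K)$ misses $Z$, then $SS(\operatorname{Ind}_\beta K)\subset S_{<i}$.*
2. *The cone of the counit $R_\beta\operatorname{Ind}_\beta K\to K$ has singular support disjoint from $Z$.*
3. *If $SS(A)\subset S_{\le i}$ and $SS(A)$ meets $S_i$, then $SS(R_\beta A)$ meets $Z$.*

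*Proof.* Put $P=G_{\geq0}$, $\mathfrak n=\mathfrak h_{<0}$ and $N=\exp\mathfrak n$.

(1) View $\operatorname{Ind}_\beta K$ as a $G$-equivariant complex on $V\times G/H$. It is obtained by applying $\operatorname{Av}_P^G\,p_*q^!$ to a complex supported on $V^\beta\times\overline{PH/H}$. Since $G/P$ is proper, its singular support projects into $G\cdot(M_{\geq0}\times\overline{PH/H})$, the closure of the stratum. For $H=G$ the same estimate gives the bound $G\cdot(SS(K)\times M_{>0})$.

(2) Let $F=p_*q^!K$. The counit is $R_\beta$ applied to $\operatorname{Av}F\to F$. Restriction to the open cell $N\subset H/H_{\geq0}$ factors this map as
$$\operatorname{Av}F\to\operatorname{Av}^NF\to F.$$
The functor $R_\beta$ inverts the second arrow, because $q^-$ is $N$-invariant and $N$ is contractible. For $H=B$ the first arrow is invertible. For $H=G$ its cone is a proper direct image from the complement of the cell. Its singular support therefore lies in $\bigcup_{g\notin NP}gM_{\geq0}$, which misses $Z$. Apply Lemma 1.

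(3) Let $A$ be a finitely generated module with $SS(A)\subset S_{\le i}$. We claim that $SS(H^j\mathcal K(A))$ meets $Z$ if and only if $j=-\dim\mathfrak n$ and $SS(A)$ meets $S_i$. The claim makes $H^{-\dim \mathfrak n}\mathcal K$ exact modulo modules whose singular support misses $Z$. It therefore implies (3) for arbitrary modules and for bounded complexes. By Lemma 1 we may assume that $SS(A)$ meets $S_i$.

Resolve $A$ by weakly equivariant filtered free modules $\mathcal D\otimes U_j$ whose associated graded resolves $\operatorname{gr}A$. Let $C_w$ be the weight $w$ part of the Lie algebra cochain complex
$$C^\bullet(\mathfrak n,\ \mathcal D/\mathfrak a\mathcal D\otimes U_\bullet).$$
The action of $\mathcal D(V^\beta)$ commutes with $N$, since $N$ moves its generators by elements of $\mathfrak a$. So $C_w$ is a complex of finitely generated free filtered $\mathcal D(V^\beta)$-modules. We compute in two ways the largest $w$ for which $SS(C_w)$ meets $Z$.

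First, the largest weight $w'$ of $\bigwedge\mathfrak n^*$ occurs only in top degree. Hence
$$C_w\simeq0\ \ (w>w_0+w'),\qquad C_{w_0+w'}\simeq\mathcal K(A)[-\dim\mathfrak n].\tag{3.1}$$

Second, $\operatorname{gr}C_w$ computes the weight $w$ part of the $N$-cohomology of $\operatorname{gr}A\otimes^L\mathbb C[M_{\le0}]$. The set $Z\times M_{<0}$ misses $S_{<i}$. It meets $S_i$ in $N\cdot Z$, because the image in $H/H_{\geq0}$ of a point of the intersection flows to the base point under $-\beta$, and so lies in $N$.

On $M\setminus S_{<i}$, filter $\operatorname{gr}A$ by powers of the ideal of $S_i$. On the open set $N\times Y\subset S_i$, the finitely many subquotients have the form $\mathcal O_N\boxtimes\mathcal G_a$, with $\mathcal G_a$ coherent on $Y$. Over $Z$, such a subquotient contributes the Koszul complex $\bigwedge^\bullet\mathfrak a\otimes\mathcal G_a$ and no higher $N$-cohomology.

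The weights of the $\mathcal G_a$ are bounded above. Let $w_1$ be the largest. As $\mathfrak a$ has negative weights, $\operatorname{gr}C_w|_Z$ is acyclic for $w>w_1$, while the cohomology of $\operatorname{gr}C_{w_1}|_Z$ is nonzero and lies in degree $0$. So $SS(H^jC_{w_1})$ meets $Z$ exactly for $j=0$.

In particular $SS(\mathcal K(A))$ meets $Z$. Comparison with (3.1) gives $w_1=w_0+w'$ and proves the claim. ∎

**Proposition 4.** *If $SS(A)\subset S_{\le i}$, the cone of $A\to\operatorname{Ind}_\beta R_\beta A$ has singular support in $S_{<i}$. Hence every unstable complex is a finite iterated extension of complexes $\operatorname{Ind}_{\beta_i}K_i$. If $H=G$ and the complex is nilpotent, the $K_i$ can be taken nilpotent.*

*Proof.* The cone has singular support in $S_{\le i}$ by Lemma 3(1). Applying $R_\beta$ to the unit gives a right inverse of the counit, so it is invertible over $Z$ by Lemma 3(2). Apply Lemma 3(3) to the cone, and iterate. ∎

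## 4. Morphisms on the semistable locus

For a finite-dimensional $H$-module $U$, let $P_U=\mathcal D\otimes^L_{U(\mathfrak h)}U\in D_H(V)$. Its underlying complex is $\mathcal D\otimes\bigwedge^\bullet\mathfrak h\otimes U$, and
$$\operatorname{Hom}_H^j(P_U,A)=H^j(H,U^*\otimes A).$$
Write $U(k)$ for the twist of $U$ by $k\xi$.

Suppose semistable points of $\mu_H^{-1}(0)$ are stable. Then $X_H=[\mu_H^{-1}(0)^{ss}/H]$ is a smooth symplectic Deligne–Mumford stack of dimension $2n$, where $n=\dim V-\dim H$. Its coarse space is projective over $M/\!/G$. On $X_H$, the complex $\operatorname{gr}P_U$ resolves the vector bundle $\mathcal U$ attached to $U$. In particular $P_U\cong H^0P_U$ modulo unstable complexes.

**Lemma 5.**

1. *If $\xi(\beta)>0$, then $R_\beta P_{U(k)}=0$ for $k\gg0$. Hence, for $k\gg0$, $P_{U(k)}$ is left orthogonal to all unstable complexes.*
2. *Suppose semistable points are stable, and let $K,A$ be finitely generated modules. Modulo unstable modules, $K$ has a resolution $Q_\bullet$ with $Q_j=H^0P_{U_j(k_j)}$, where each $k_j$ can be chosen arbitrarily large once $U_j$ is chosen. For large $k_j$, the complex $\operatorname{Hom}(Q_\bullet,A)$ computes $\operatorname{Hom}^*_\xi(K,A)$. It has an exhaustive, termwise bounded below filtration whose associated graded computes $\operatorname{Ext}^*_{X_H}(\operatorname{gr}K,\operatorname{gr}A)$. In particular $\operatorname{Hom}^j_\xi(K,A)=0$ for $j>2n$.*

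*Proof.* (1) For $k\gg0$, all weights of $\mathcal D/\mathfrak a\mathcal D\otimes\bigwedge\mathfrak h\otimes U(k)$ exceed $w_0$. Now use Proposition 4 and adjunction.

(2) Let $\mathcal F$ be an equivariant coherent sheaf on $\mu_H^{-1}(0)$. Serre's theorems, on $M\times G/H$ and on its quotient, give
$$H^j(H,U(k)^*\otimes\Gamma(\mathcal F))=\operatorname{Ext}^j_{X_H}(\mathcal U(k),\mathcal F)\qquad(k\gg0),\tag{4.1}$$
with both sides zero for $j>0$.

Multiply generators of $\operatorname{gr}K$ by high powers of semi-invariants. This gives a map $U_0(k_0)\to\operatorname{gr}K$ that generates on $X_H$. By (4.1) it lifts to a filtered map $Q_0\to K$, which is surjective on associated graded sheaves over $X_H$, and hence strict there. Repeat with the kernel.

Then $\operatorname{gr}Q_\bullet$ is a locally free resolution of $\operatorname{gr}K$ on $X_H$. Choose each $k_j$ so large that (1) applies and (4.1) holds for $\operatorname{gr}A$. The assertions follow. ∎

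## 5. Proof of Theorem A

Call a simple nilpotent module *induced* if it is a composition factor of $\operatorname{Ind}_\beta K'$, with $\beta$ nontrivial and $K'$ nilpotent. This property is preserved by $\mathbb D$.

**Proposition 6.** *Suppose $T_0=1$, and let $K$ be a simple nilpotent module that is not induced. Then $K$ is cuspidal and $\dim V=\dim G$. Moreover $\operatorname{Hom}_G^j(K,A)=0$ for all $j>0$ and all finitely generated modules $A$.*

*Proof.* Put $d=\dim V-\dim G$ and $m=\dim G/B$. Fix a cocharacter $\beta_0\ne0$. After conjugating it, choose a regular dominant $\xi$ with $\xi(\beta_0)>0$ that lies in no proper subspace spanned by weights of $V$. We work with $H=B$. By the Hilbert–Mumford criterion, semistable points are stable. So Lemma 5(2) applies, with $n=d+m$.

*Step 1: averages of unstable complexes.* Let $\mathcal I\subset D_G(V)$ consist of the nilpotent complexes whose composition factors are all induced. We claim that if $C\in D_B(V)$ is unstable, then every morphism $K\to\operatorname{Av}_B^GC$ factors through $\mathcal I$.

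We have $\operatorname{Av}_B^G\operatorname{Ind}^B_\beta=\operatorname{Ind}^G_\beta\operatorname{Av}_{B_\beta}^{G_\beta}$. By Proposition 4, $\operatorname{Av}C$ is therefore an iterated extension of complexes $\operatorname{Ind}^G_\beta K'$ with $\beta\neq0$. A morphism from a nilpotent complex $A$ to such a complex factors through $\operatorname{Ind}_\beta R_\beta A\in\mathcal I$. Lemma 2 gives the claim.

Since $K\to\operatorname{Av}_B^GK$ is split injective, it follows that $K$ is not unstable for $B$.

*Step 2: two computations.* Fix a weight $\kappa_0$, and let $\kappa=\kappa_0+k\xi$ with $k\gg0$. Let $U_\kappa$ be the irreducible $G$-module of highest weight $\kappa$, and let $P_\kappa\in D_B(V)$ be attached to the character $\kappa$.

By Borel–Weil–Bott, $\operatorname{Hom}^*_B(P_\kappa,A)=\operatorname{Hom}^*_G(P_{U_\kappa},A)$ for $A\in D_G(V)$. As $\operatorname{Av}[2m]$ is left adjoint to the forgetful functor, $\operatorname{Av}P_\kappa=P_{U_\kappa}[-2m]$.

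Self-duality of the Chevalley–Eilenberg complex gives $\mathbb DP_U=P_{U'}[d]$, where $U'$ is $U^*$ twisted by a fixed character and $U''=U$. Therefore
$$\operatorname{Hom}^j_B(K,P_\kappa)=\operatorname{Hom}_G^{j-2m-d}(P_{U'_\kappa},\mathbb DK).\tag{5.1}$$
This vanishes unless $j=2m+d$. In that degree its dimension is the multiplicity $[\mathbb DK:U'_\kappa]$, which is finite by nilpotence.

Nilpotence also implies that $\operatorname{gr}K$ has proper support in $X_B$. By Serre duality and (4.1), $\operatorname{Ext}^j_{X_B}(\operatorname{gr}K,\operatorname{gr}P_\kappa)$ vanishes for $j\ne2n$ and has dimension $[K:U_\kappa]$ for $j=2n$. By Lemma 5(2), the same holds for $\operatorname{Hom}^j_\xi(K,P_\kappa)$.

*Step 3: comparison.* We claim that the map
$$\operatorname{Hom}_B^*(K,P_\kappa)\to\operatorname{Hom}^*_\xi(K,P_\kappa)\tag{5.2}$$
is bijective.

An element of the kernel factors through an unstable complex. By Step 1, the corresponding map $P_{U'_\kappa}\to\mathbb DK$ in (5.1) factors through $\mathbb DI$ for some $I\in\mathcal I$. If it were nonzero, $\mathbb DK$ would be a quotient of $H^0(\mathbb DI)$, and $K$ would be induced. So (5.2) is injective, and
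$$[\mathbb DK:U'_\kappa]\le[K:U_\kappa].$$
The same argument for $\mathbb DK$, with $\xi$ replaced by the highest weight of $U_\xi^*$, gives the opposite inequality. This proves the claim.

*Step 4: splitting.* Call a weight $\kappa$ *good* if the conclusions of Steps 2 and 3 hold for it, $R_{\beta_0}P_\kappa=0$, and $P_\kappa$ is left orthogonal to unstable complexes. For every $\kappa_0$, the weight $\kappa_0+k\xi$ is good for $k\gg0$.

Resolve $K$ as in Lemma 5(2), with all weights of all $U_j(k_j)$ good, and truncate at length at least $2n$. Since $\operatorname{Hom}^{>2n}_\xi$ vanishes between modules, $K$ is a retract of the truncation in the quotient category. Thus, in the quotient, $\mathrm{id}_K$ factors as $K\to Q\to K$, where $Q$ lies in the triangulated hull of the good $P_\kappa$.

The first arrow lifts to $D_B(V)$ by (5.2), and the second lifts by orthogonality. The lifted composite is a nonzero scalar, because $K$ is simple and not unstable. Hence $K$ is a direct summand of $Q$ in $D_B(V)$.

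*Step 5: conclusion.* It follows that $R_{\beta_0}K=0$. As $\beta_0$ was arbitrary, $K$ is cuspidal. Also, (5.2) is nonzero for some good $\kappa$. Comparing degrees gives $2m+d=2n$, so $d=0$ and $n=m$.

Finally, $K$ is left orthogonal to unstable complexes. For a finitely generated $G$-equivariant module $A$ we get
$$\operatorname{Hom}^*_G(K,A)\otimes H^*(G/B)=\operatorname{Hom}^*_B(K,A)=\operatorname{Hom}^*_\xi(K,A).$$
The right side vanishes above degree $2m$, while $H^{2m}(G/B)\neq0$. Hence $\operatorname{Hom}^{>0}_G(K,A)=0$. ∎

For general $T_0$, choose a connected subgroup $G^1$ such that $G^1\times T_0\to G$ is an isogeny. Passing to $G^1$ does not affect being simple, nilpotent, induced or cuspidal. For modules we have $\operatorname{Hom}^*_G=\operatorname{Hom}^*_{G^1}\otimes H^*_{T_0}$.

**Cleanness.** Let $K$ be simple, nilpotent and not induced. Applying Proposition 6 to $K$ and to $\mathbb DK$ gives:

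$(*)$ *$K$ has no Ext with any other simple holonomic module, and $\operatorname{Hom}_{G^1}^*(K,K)=\mathbb C$. Hence a shift of $K$ is a summand of every holonomic complex in $D_{G^1}(V)$ that has $K$ as a composition factor.*

Let $j:O\to V$ be any smooth, $G$-stable, dense open subset of the support on which $K$ is a connection $\mathcal E$. The complexes $j_!\mathcal E$ and $j_*\mathcal E$ are indecomposable, so both equal $K$ by $(*)$. This remains true after shrinking $O$. Hence $O$ has no proper nonempty closed $G$-stable subset, and it is an orbit. In particular $K$ is regular.

Suppose $V\neq0$. The module $\delta_0$ is not cuspidal: all its restrictions are nonzero, and it is not nilpotent if $G$ acts trivially. So $0\in\overline O\setminus O$. The IC sheaf of the trivial local system has nonzero stalk at $0$, so $\mathcal E$ is nontrivial when $\lambda=0$.

**Existence.** By induction on $\dim V+\dim G$ and transitivity, every simple nilpotent module is a composition factor of some $\operatorname{Ind}_\gamma K$ with $K$ not induced. Here $\gamma$ can be taken nontrivial if the module is induced. The complex $\operatorname{Ind}_\gamma K$ is semisimple by the decomposition theorem ([BBD] for finite monodromy, [Mo] in general), so composition factors are summands.

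This proves existence in A(1). It also shows that induced modules are not cuspidal, so the preceding paragraphs prove A(3).

**Orthogonality.** We treat two settings together. In the first, cocharacters lie in $T$. In the second, $\lambda=0$ and cocharacters lie in $T\times\mathbb C^\times$, where $\mathbb C^\times$ acts by $\sigma$. On holonomic complexes, $\operatorname{Ind}_\beta$ always has the left adjoint $q_!p^*$, which we still denote by $R_\beta$.

A *standard complex* is a complex $\operatorname{Ind}_\gamma K$ with $K$ cuspidal for $(G_\gamma,V^\gamma)$. In the second setting we require $\gamma$ to have positive last component. In both settings, every cocharacter acts on $V^\gamma\oplus\mathfrak g_\gamma$ as a rational cocharacter of $T$.

**Lemma 7.**

1. *$R_\beta\operatorname{Ind}_\gamma K$ is a direct sum of even shifts of the complexes $\operatorname{Ind}^{G_\beta}_{w\gamma}(wK)$. The sum runs over those $w\in W_\beta\backslash W/W_\gamma$ for which $\beta$ acts trivially on $V^{w\gamma}\oplus\mathfrak g_{w\gamma}$. The same holds for the right adjoint of $\operatorname{Ind}_\beta$.*
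2. *$\operatorname{Hom}^*$ between standard complexes is even and finite-dimensional in each degree. It vanishes unless their triples are conjugate.*

*Proof.* Filter $G/G_{\gamma\geq0}$ by orbits of $G_{\beta\geq0}$, and use base change. The stratum indexed by $w$ is the stack
$$(V_{\beta\geq0}\cap V_{w\gamma\geq0})/(G_{\beta\geq0}\cap G_{w\gamma\geq0}).$$
Integrating over the directions in which both weights are positive contributes only an even shift. So this stratum contributes an even shift of
$$\operatorname{Ind}^{G_\beta}_{w\gamma}R_\beta^{G_{w\gamma}}(wK).$$
By cuspidality, this proves (1) with a filtration in place of the direct sum.

Now apply $\operatorname{Hom}^*(-,K')$, with $K'$ cuspidal on $V^\beta$. Only terms with $(G_{w\gamma},V^{w\gamma})=(G_\beta,V^\beta)$ survive. By $(*)$, such a term vanishes unless $wK\cong K'$, and it is then an even shift of the cohomology of the classifying space of a torus. This proves (2).

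By (2), the filtration splits. The statement for the right adjoint follows by duality. ∎

Lemma 7(2) gives uniqueness in A(1), and A(2). Theorem A is proved.

## 6. Ext groups in the Higgs category

From now on $H=G$, and standard complexes are those of the second setting.

**Lemma 8.** *The simple objects of $p\mathcal O$ are exactly the simple summands of shifts of standard complexes.*

*Proof.* Let $\tilde G=G\times\mathbb C^\times$, with second projection $\nu$. Apply Hilbert–Mumford to the point $(x,1)\in M\oplus\mathbb C_\nu$. This shows that $\Lambda$ is the union of the sets $G\cdot M_{\gamma>0}$ with $\nu(\gamma)>0$.

On a simple object of $p\mathcal O$, the vector field of $\sigma$ acts semisimply, with eigenvalues in one coset of $\mathbb Z$. So the object is a twisted $\tilde G$-equivariant module that is nilpotent and $\nu$-unstable. By Proposition 4 it is a composition factor of $\operatorname{Ind}_\beta K'$, with $\nu(\beta)>0$ and $K'$ simple nilpotent.

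By Theorem A and transitivity, it is a summand of a shift of $\operatorname{Ind}_\gamma K$, with $\nu(\gamma)>0$ and $K$ cuspidal for $\tilde G_\gamma$. Since $\tilde G_\gamma=G_\gamma\cdot\gamma(\mathbb C^\times)$, the module $K$ is cuspidal for $G_\gamma$.

Conversely, a standard complex has singular support in $\Lambda$ and is equivariant for a power of $\sigma$. ∎

Let $\mathcal L$ consist of the finite sums of shifts of simple objects of $p\mathcal O$. By Lemmas 7 and 8, these categories are preserved by $\operatorname{Ind}_\beta$ and $R_{\pm\beta}$ for cocharacters $\beta$ of $T$.

**Proposition 9.** *For any character $\xi$ and any $L,L'\in\mathcal L$, the map*
$$\operatorname{Hom}^*_G(L,L')\to\operatorname{Hom}^*_\xi(L,L')$$
*is surjective. Its kernel is spanned by the morphisms that factor through the complexes $\operatorname{Ind}_{\beta_i}R_{\beta_i}L$.*

*Proof.* We use induction on $\dim V+\dim G$. Write $\operatorname{Hom}^*_{(i)}$ for morphisms modulo complexes with singular support in $S_{\le i}$, and put $\beta=\beta_i$. It suffices to show, for all $L,L'\in\mathcal L$, that
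$$\operatorname{Hom}^*_{(i-1)}(L,L')\to\operatorname{Hom}^*_{(i)}(L,L')$$
is onto, and that its kernel consists of the morphisms factoring through $\operatorname{Ind}_\beta R_\beta L$. If $\beta$ is trivial, then $S_{\le i}=M$ and this is clear. Assume that $\beta$ is nontrivial.

By Lemmas 1 and 3(1), the adjunctions descend to the quotient categories. By Lemma 3(2) and Proposition 4, the cone of $L\to\operatorname{Ind}_\beta R_\beta L$ is left orthogonal, modulo $S_{<i}$, to all complexes with singular support in $S_{\le i}$. Suppressing an even shift in the outer terms, we get an exact sequence of $H^*_G$-modules
$$\mathsf N\to\operatorname{Hom}^*_{(i-1)}(L,L')\to\operatorname{Hom}^*_{(i)}(L,L')\xrightarrow{\ \partial\ }\mathsf N[1],$$
where $\mathsf N=\operatorname{Hom}^*_{\xi_\beta}(R_\beta L,R_{-\beta}L')$. We must show that $\partial=0$. This follows from two facts about homogeneous elements $a\in H_G^*=\mathbb C[\mathfrak t]^W$.

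*(i) If $a(\beta)\neq0$, then $a$ acts injectively on $\mathsf N$.* Up to isogeny, $G_\beta=G^\flat\times\beta(\mathbb C^\times)$, and the second factor acts trivially on $V^\beta$. So morphisms between semisimple complexes are $\operatorname{Hom}^*_{G^\flat}\otimes\mathbb C[u]$, compatibly with composition.

By induction, $\mathsf N$ is the quotient of such a space by the morphisms factoring through unstable objects of $\mathcal L$ for the pair $(G_\beta,V^\beta)$. Thus $\mathsf N=\mathsf N^\flat\otimes\mathbb C[u]$. The leading coefficient of $a$ as a polynomial in $u$ is a nonzero scalar, which proves (i).

*(ii) Some $a$ with $a(\beta)\ne0$ kills $L$ modulo $S_{\le i}$.* We may take $L=\operatorname{Ind}_\gamma K$ standard. Then $L=\operatorname{Av}_{G_\gamma}^GF_\gamma$, where $F_\gamma$ is, up to shift, the external product of $K$ with the constant sheaf on $V_{\gamma>0}$.

Let $J\subset H^*_{G_\gamma}$ be the annihilator of $L$ modulo $S_{\le i}$. Since $H^*_{G_\gamma}$ is finite over $H^*_G$, it suffices to find, for each $\beta'\in W\beta$, an element of $J$ that is nonzero at $\beta'$.

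By $(*)$, $H^*_{G_\gamma}$ acts on $K$ through restriction to the span of the trivial cocharacters of $(G_\gamma,V^\gamma)$. This settles the case where $\beta'$ is not one of them.

Otherwise put $\gamma'=\gamma+r\beta'$ with $r\gg0$. It has the same fixed pair as $\gamma$. Let $e$ be the Euler class of the sum of the weight spaces of $V$ on which $\gamma$ and $\gamma'$ have opposite signs. Then $e(\beta')\ne0$. The restriction and Gysin maps for $V_{\gamma>0}\cap V_{\gamma'>0}$ factor $e\cdot\mathrm{id}_{F_\gamma}$ through a shift of $F_{\gamma'}$. The complex $\operatorname{Av}F_{\gamma'}=\operatorname{Ind}_{\gamma'}K$ has singular support in $G\cdot M_{\beta\geq0}\subset S_{\le i}$. Hence $e\in J$. ∎

Let $\mathcal C$ be the thick subcategory generated by a family of standard complexes. Suppose it is stable under $\operatorname{Ind}_\beta R_{\pm\beta}$ for all cocharacters $\beta$ of $T$. Let $\mathcal C^{us}$ be its subcategory of unstable objects.

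**Lemma 10.** *The category $\mathcal C/\mathcal C^{us}$ embeds fully faithfully in the quotient of $D_G(V)$ by unstable complexes. If $\operatorname{Hom}_G^*(A,\mathcal C)=0$, then $\operatorname{Hom}^*_\xi(A,\mathcal C)=0$.*

*Proof.* A morphism $\operatorname{Ind}_{\beta_i}K'\to C$ with $C\in\mathcal C$ factors through a shift of $\operatorname{Ind}_{\beta_i}R_{-\beta_i}C\in\mathcal C^{us}$. By Proposition 4 and Lemma 2, every morphism from an unstable complex to $C$ factors through $\mathcal C^{us}$. So every roof $A\to C_1\leftarrow C$ can be replaced by one with $C_1\in\mathcal C$. Both assertions follow. ∎

## 7. Free actions exclude nontrivial cuspidal supports

In this section $G$ acts freely on $\mu^{-1}(0)^{ss}$, so $X$ is a smooth variety of dimension $2n$.

**Lemma 11.** *Let $A,A'$ be holonomic complexes, strongly equivariant for $G$ and for a power of $\sigma$, with $SS(A')\subset\Lambda$. Then $\operatorname{Hom}^*_\xi(A,A')$ is finite-dimensional. Its Euler characteristic $\chi(A,A')$ is a bilinear function of the characteristic cycles of $A$ and $A'$.*

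*Proof.* We may assume that $A,A'$ are modules. Choose the filtrations and the resolution $Q_\bullet\to A$ of Lemma 5(2) to be weakly $\mathbb C^\times$-equivariant.

The support of $\operatorname{gr}A'$ in $X$ is proper over $\Lambda/\!/G$, which $\sigma$ contracts to a point. So $\operatorname{Ext}^*_X(\operatorname{gr}A,\operatorname{gr}A')$ has finite-dimensional weight spaces, with weights bounded on one side.

The derivative of the weak action on $Q_\bullet$, minus the corresponding vector field, is a $\mathcal D$-linear chain map inducing zero on $A$. Hence $\mathbb C^\times$ acts trivially on $\operatorname{Hom}^*_\xi(A,A')$. This space is therefore finite-dimensional, and $\chi(A,A')$ equals the equivariant Euler character $\chi_t(\operatorname{gr}A,\operatorname{gr}A')$.

Put $t=e^u$. Localization and Riemann–Roch give
$$\chi(A,A')=\int_X\operatorname{ch}(\operatorname{gr}A)^\vee\operatorname{ch}(\operatorname{gr}A')\operatorname{td}(X).$$
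The integral is defined by localization to the fixed locus of the support, which is proper. Freeness ensures that there are no orbifold terms. A term of complex degree $2n+k$ in the integrand contributes a multiple of $u^k$. Both Chern characters begin in degree $n$ with the characteristic cycle, so the constant term is $(-1)^n\int_X[CC(A)]\,[CC(A')]$. ∎

**Proposition 12.** *Every standard complex $L=\operatorname{Ind}_\gamma K$ with $V^\gamma\ne0$ is unstable.*

*Proof.* By Theorem A(3), $K=j_!\mathcal E$ for a local system $\mathcal E$ on an orbit $j:O\to V^\gamma$. Put
$$K''=j_!\mathcal O_O,\qquad L''=\operatorname{Ind}_\gamma K''.$$
The complex $K''$ need not be nilpotent. It is indecomposable. If it had a cuspidal composition factor, it would equal that factor by $(*)$, contradicting A(3). So $K''$ is orthogonal to all cuspidal modules.

Let $\mathcal C$ be generated by the standard complexes whose triple is conjugate to that of $L$. By Lemma 7(1), $\mathcal C$ satisfies the hypothesis of Lemma 10, and the right adjoint of $\operatorname{Ind}_\gamma$ sends its generators to sums of shifts of cuspidal modules. Thus $\operatorname{Hom}^*_G(L'',\mathcal C)=0$. Lemma 10 gives $\chi(L'',L)=0$.

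The stalkwise Euler characteristic of $K$ is $\operatorname{rk}\mathcal E$ times that of $K''$. The same then holds for $L$ and $L''$. By Kashiwara's index theorem, $CC(L)=\operatorname{rk}\mathcal E\cdot CC(L'')$. Lemma 11 now gives $\chi(L,L)=0$.

But $\operatorname{Hom}^*_\xi(L,L)$ is concentrated in even degrees, by Lemma 7(2) and Proposition 9. It is therefore zero, and $L$ is unstable. ∎

## 8. Proofs of Theorem B and Corollary C

Let $L$ be the sum of the $L_\gamma$, one for each of the finitely many subspaces $V_{\gamma>0}$ with $\gamma\in\Gamma$. Put $\mathsf A=\operatorname{Hom}^*_G(L,L)$.

Call $\gamma$ *unbounded* if $M_{\gamma>0}\subset M_{\beta\geq0}$ for some nonzero cocharacter $\beta$ of $T$ with $\xi(\beta)\geq0$. Let $I\subset\mathsf A$ be the ideal generated by the projections to the $L_\gamma$ with $\gamma$ unbounded. We use two results of Webster, neither of which assumes $(\dagger)$ or $(\dagger')$:

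* $\mathcal O_C$ is equivalent to the category of finite-dimensional $\mathsf A/I$-modules, and this defines its graded lift [W, §§4.1–4.2].
* The dg algebra $\operatorname{RHom}_G(L,L)$ is formal [W, §2.8].

**Proof of B(1).** Perturbing $\gamma$ shows that $L_\gamma$ is, up to shift, a standard complex with triple $(T,0,\mathbb C)$.

If $\gamma$ is unbounded, then $SS(L_\gamma)\subset G\cdot M_{\beta\geq0}$ contains no stable point, so $L_\gamma$ is unstable. Conversely, by Lemma 7(1), $\operatorname{Ind}_{\beta_i}R_{\beta_i}L_\gamma$ is a sum of shifts of complexes $L_{w\gamma+r\beta_i}$ with $r\gg0$. The cocharacters $w\gamma+r\beta_i$ lie in $\Gamma$ and are unbounded. Proposition 9 therefore gives
$$\operatorname{Hom}^*_\xi(L,L)=\mathsf A/I.\tag{8.1}$$
In the quotient, $L$ is a sum of shifts of the summands of $S$, each occurring at least once. So $\mathsf A/I$ is graded Morita equivalent to $E$.

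**Proof of B(2).** Let $\mathcal C$ be the thick subcategory generated by $L$. It satisfies the hypothesis of Lemma 10, and formality identifies it with $\operatorname{Perf}(\mathsf A)$.

By (8.1), each unstable simple summand of $L$ is, up to shift, a summand of an $L_\gamma$ with $\gamma$ unbounded. So $-\otimes^L_{\mathsf A}\mathsf A/I$ kills $\mathcal C^{us}$ and induces a functor
$$\mathcal C/\mathcal C^{us}\to\operatorname{Perf}(\mathsf A/I)\simeq\operatorname{Perf}(E).$$
By Lemma 10 and (8.1), it is bijective on morphisms between shifts of $L$. The source has a bounded t-structure, so it is idempotent complete. The functor is therefore an equivalence.

It identifies $\mathcal O^{\rm pr}_H$ with the extension closure of the summands of $E$. The algebra $E$ is nonnegatively graded with $E_0$ semisimple. So the objects of this closure are the one-sided twisted complexes with differential in $E_1$. The equation $d^2=0$ says exactly that such a complex is a nilpotent $E^!$-module. The graded objects are the linear complexes of projective $E$-modules [MOS], which form the Koszul dual category of [W].

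**Proof of B(3).** By Lemmas 7 and 8 and Proposition 9, $\mathcal O_H$ is a direct sum of subcategories indexed by conjugacy classes of triples. If $V^\gamma=0$, cuspidality forces $G_\gamma=T$. When $\Gamma$ is deep, every standard complex with triple $(T,0,\mathbb C)$ is a shift of some $L_{\gamma'}$ with $\gamma'\in\Gamma$. So $\mathcal O_H^{\rm pr}$ is the summand attached to that triple. If the action is free, all other summands vanish by Proposition 12. ∎

**Proof of Corollary C.** The quotient of the category of finitely generated modules by the unstable ones is the category of coherent modules over the quantized structure sheaf of $X$ [BPW, §5]. By Lemma 5 it has enough projectives, and $\operatorname{Hom}_\xi^*$ computes its Ext groups.

When $X^\sigma$ is finite, $\mathcal O_H$ is a highest weight category, and its bounded derived category embeds fully faithfully in that of all coherent modules ([BLPW, §5] and [Lo], with the localization theorem [BPW, Cor. B.1]).

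Hence $E^!$ is finite-dimensional. The projective generator $\mathsf P=E^!$ of $\mathcal O_H$ satisfies $\operatorname{Hom}^*_\xi(\mathsf P,S)=E_0$. Under Theorem B(2), the left side is the cohomology of the Koszul complex of $E$. So $E$ is Koszul, and therefore so is $E^!$. ∎

**An example beyond quivers and tori.** Let $G=SL_2\times\mathbb C^\times$, let $\xi$ be the second projection, and let $V=(\mathbb C^2)^{\oplus k}\oplus(\mathbb C^2\otimes\xi)$ with $k\geq2$. Hyperkähler rotation identifies $X$, as a manifold, with the free quotient
$$\{a,b\in\mathbb C^{2k}:(a,a)=(b,b)=0,\ (a,b)=1\}/\mathbb C^\times .$$
So Theorem B(3) applies.

This space is an affine bundle over the quadric of dimension $2k-2$, whose middle Betti number is $2$. The tautological $G$-bundle reduces to $\mathbb C^\times$, so $H_G^*\to H^*(X)$ is not surjective. For quiver varieties this map is always surjective [MN2]. The duality thus holds even in theories where Kirwan surjectivity fails.

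## References

[AB] M. Atiyah, R. Bott, *The Yang–Mills equations over Riemann surfaces*, Phil. Trans. R. Soc. A 308 (1983).

[BBD] A. Beilinson, J. Bernstein, P. Deligne, *Faisceaux pervers*, Astérisque 100 (1982).

[BFN] A. Braverman, M. Finkelberg, H. Nakajima, *Towards a mathematical definition of Coulomb branches of 3-dimensional N=4 gauge theories, II*, Adv. Theor. Math. Phys. 22 (2018).

[BL] R. Bezrukavnikov, I. Losev, *Etingof's conjecture for quantized quiver varieties*, Invent. Math. 223 (2021).

[BLPW] T. Braden, A. Licata, N. Proudfoot, B. Webster, *Quantizations of conical symplectic resolutions II*, Astérisque 384 (2016).

[BLPW2] T. Braden, A. Licata, N. Proudfoot, B. Webster, *Hypertoric category O*, Adv. Math. 231 (2012).

[BPW] T. Braden, N. Proudfoot, B. Webster, *Quantizations of conical symplectic resolutions I*, Astérisque 384 (2016).

[DG] V. Drinfeld, D. Gaitsgory, *On a theorem of Braden*, Transform. Groups 19 (2014).

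[FLX] J. Fang, Y. Lan, J. Xiao, *On singular supports of Lusztig's perverse sheaves*, arXiv:2401.02770.

[H] L. Hennecart, *Microlocal characterization of Lusztig sheaves for affine quivers and g-loops quivers*, arXiv:2006.12780.

[HL] D. Halpern-Leistner, *The derived category of a GIT quotient*, J. Amer. Math. Soc. 28 (2015).

[Ki] F. Kirwan, *Cohomology of quotients in symplectic and algebraic geometry*, Princeton, 1984.

[Lo] I. Losev, *On categories O for quantized symplectic resolutions*, Compos. Math. 153 (2017).

[LY] G. Lusztig, Z. Yun, *Z/m-graded Lie algebras and perverse sheaves, I*, Represent. Theory 21 (2017).

[MN1] K. McGerty, T. Nevins, *Morse decomposition for D-module categories on stacks*, arXiv:1402.7365.

[MN2] K. McGerty, T. Nevins, *Kirwan surjectivity for quiver varieties*, Invent. Math. 212 (2018).

[Mo] T. Mochizuki, *Asymptotic behaviour of tame harmonic bundles and an application to pure twistor D-modules*, Mem. Amer. Math. Soc. 185 (2007).

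[MOS] V. Mazorchuk, S. Ovsienko, C. Stroppel, *Quadratic duals, Koszul dual functors, and applications*, Trans. Amer. Math. Soc. 361 (2009).

[OAI] OpenAI, *The equivariant cohomological Hikita conjecture for arbitrary quivers*, preprint, 2026.

[VV] M. Varagnolo, E. Vasserot, *The non symmetric Hikita conjecture*, arXiv:2611.27331.

[W] B. Webster, *Koszul duality between Higgs and Coulomb categories O*, arXiv:1611.06541.

[W2] B. Webster, *On generalized category O for a quiver variety*, Math. Ann. 368 (2017).
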